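\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\coin}{\mathtt{coin}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Classification of the Phase Diagrams of Bidimensional Models with Finite-Range Potentials}
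\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The phase diagram of a potential is the set of pairs $(\beta,\mu)$ such that $\mu$ is an equilibrium measure at inverse temperature $\beta\geq1$. We classify the phase diagrams of integer-valued finite-range potentials on bidimensional full shifts, up to homeomorphisms that preserve $\beta$ and are affine in $\mu$. They are exactly the effectively closed families of non-empty faces of the simplex of invariant measures of a full shift. In particular, every computable continuous potential, of any range and in any dimension, has the same phase diagram as a finite-range potential in dimension $2$.

We deduce that the possible sets of temperatures of phase coexistence are exactly the effective $F_\sigma$ sets, and that one finite-range potential can have a chaotic temperature dependence at almost every low positive temperature.
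\end{abstract}

\section{Introduction}

A lattice model with finitely many spin values is given by a potential $\varphi$ on a full shift. Its homogeneous states at inverse temperature $\beta$ are the equilibrium measures of $\beta\varphi$. They form a simplex $\cM_e(\beta\varphi)$ whose extreme points are the pure phases. We ask which simplices arise when $\varphi$ has finite range, and how they can vary with $\beta$.

Much is known about the limit $\beta\to+\infty$. Van Enter and Ruszel~\cite{vER} found a model with continuous spins whose Gibbs measures diverge in this limit. For finite alphabets and finite range this cannot happen in dimension one, by Br\'emont~\cite{Bremont}. It does happen for $d\geq3$, by Chazottes and Hochman~\cite{CH}, and for $d=2$, by Barbieri, Bissacot, Dalle Vedove and Thieullen~\cite{BBDT} and by Chazottes and Shinoda~\cite{CS}. These proofs use the theorems that simulate effectively closed subshifts by subshifts of finite type~\cite{Hochman,AS,DRS}. Gayral, Sablik and Taati~\cite{GST} went on to classify the sets of zero-temperature accumulation points of uniformly chaotic models. In all these constructions the tiling is controlled up to a finite scale that depends on $\beta$. The equilibrium measures are therefore located only approximately, and $\cM_e(\beta\varphi)$ is not determined at any given low temperature.

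At positive temperature, potentials of infinite range are known to be very flexible; see Israel~\cite{Israel}, Kucherenko, Quas and Wolf~\cite{KQW}, and Kucherenko and Quas~\cite{KQ}, who prescribe the pressure function and vary the number of pure phases with $\beta$. For finite range, the theory of Pirogov and Sinai~\cite{PS} gives regular diagrams when there are finitely many periodic ground states and a Peierls condition holds. Outside this setting, fault-tolerant cellular automata provide interesting examples. Marsan, Sablik and T\"orm\"a~\cite{MST} obtained a noisy automaton with at least two ergodicity transitions, and Mi\k{e}kisz and Taati~\cite{MT} obtained non-periodic Gibbs states in dimension $4$. Both papers leave open the description of all the states. There are also universality and uncomputability results for finite spin systems~\cite{DC} and for quantum ground states~\cite{BCW}.

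Let $\Sigma^d(\cB)=\cB^{\ZZ^d}$, and let $\cM(\Sigma^d(\cB))$ be its simplex of invariant probability measures. The \emph{phase diagram} of a potential $\varphi$ is
\[
\mathcal D(\varphi):=\{(\beta,\mu):\beta\geq1,\ \mu\in\cM_e(\beta\varphi)\}.
\]
Two sets of this form are \emph{isomorphic} if there is a homeomorphism between them that preserves $\beta$ and is affine on each fibre. A phase diagram obeys two simple constraints. Its fibres are non-empty faces, and it is effectively closed when $\varphi$ is computable. Our main result says that, up to isomorphism, finite range and dimension $2$ impose nothing more.

\begin{theorem}\label{thm:main}
Let $\cB$ be a finite alphabet and $d\geq1$. Let $\cF\subseteq[1,+\infty)\times\cM(\Sigma^d(\cB))$ be an effectively closed set whose fibres $\cF_\beta$ are non-empty faces of $\cM(\Sigma^d(\cB))$. Then there is an integer-valued finite-range potential $\varphi$ on a bidimensional full shift such that $\mathcal D(\varphi)$ is isomorphic to $\cF$. Moreover, the pressure of $\beta\varphi$ is real-analytic on $[1,+\infty)$.

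Conversely, the phase diagram of every computable potential on $\Sigma^d(\cB)$ is effectively closed, and its fibres are non-empty faces.
\end{theorem}

The first consequence is a simulation theorem at positive temperature.

\begin{corollary}\label{cor:simulation}
Every computable potential on a full shift of any dimension has a phase diagram isomorphic to that of a bidimensional finite-range potential. For every non-empty effectively closed subshift $X$, there is a bidimensional finite-range potential $\varphi$ such that $\cM_e(\beta\varphi)$ is affinely homeomorphic to the simplex of invariant measures of $X$ for every $\beta\geq1$.
\end{corollary}

\begin{corollary}\label{cor:coexistence}
A subset of $[1,+\infty)$ is the set of $\beta\geq1$ at which some integer-valued bidimensional finite-range potential has several equilibrium measures if and only if it is an effective $F_\sigma$ set.
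\end{corollary}

For instance, phases can coexist exactly at the rational inverse temperatures, or exactly on a Cantor set.

Call $\varphi$ \emph{chaotic at} $\beta_0$ if every choice of measures $\mu_\beta\in\cM_e(\beta\varphi)$ diverges both as $\beta\uparrow\beta_0$ and as $\beta\downarrow\beta_0$. The question of chaos at positive temperature was raised in~\cite{vER}. Coronel and Rivera-Letelier~\cite{CRL} found divergence at a positive temperature for the geometric Gibbs states of quadratic-like maps.

\begin{corollary}\label{cor:chaos}
There is a bidimensional finite-range potential that is chaotic at Lebesgue almost every $\beta_0>1$.
\end{corollary}

One cannot ask for chaos at every $\beta_0$. The map $\beta\mapsto\cM_e(\beta\varphi)$ is upper semicontinuous, hence continuous on a residual set~\cite{Fort}. Theorem~\ref{thm:main} also fails in dimension one and near $\beta=0$, where finite-range potentials have a unique equilibrium measure. We point out that our isomorphisms do not preserve entropy or pressure, and that we do not describe the Gibbs measures that are not translation invariant.

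Our model has two layers. The first is a self-simulating tiling in the style of Durand, Romashchenko and Shen~\cite{DRS}. The difficulty is that small thermal defects have a free energy which depends on the tiling around them, and over a large region this can outweigh the cost of a large defect. A related obstruction for ground states is studied in~\cite{Miekisz}. We remove the dependence by making each macro-tile hide its content from local observers. This idea comes from private circuits~\cite{ISW}, and we implement it with Barrington's branching programs~\cite{Barrington}, randomized as in Kilian~\cite{Kilian}. A renormalization of the type introduced by Brydges and Yau~\cite{BY} then contracts. It shows that the first layer has a unique equilibrium measure, which is ordered at all scales.

The second layer is a directed circuit, laid out by the first one. As for probabilistic cellular automata~\cite{GKLM}, all its stationary behaviors have exactly the same free energy. It corrects its errors by nested majority votes, following von Neumann, Cirel'son and G\'acs~\cite{vN,Cirelson,Gacs}. At every scale it measures the temperature and passes a pattern over $\cB$ down to the scale below, discarding the patterns that are atypical for $\cF_\beta$. An equilibrium measure is then the same thing as a law for the pattern received from infinity.

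Section~\ref{sec:outline} gives the definitions, states the properties of the model, and deduces the theorem and its corollaries from them. Section~\ref{sec:construction} constructs the model. Section~\ref{sec:analysis} carries out the renormalization. Section~\ref{sec:computability} contains the arguments from computability.

\section{Definitions and outline of the proof}\label{sec:outline}

\begin{definition}
The shift acts on $\Sigma^d(\cB)$ by $\sigma^u(x)(v)=x(u+v)$. A \emph{potential} is a continuous real function $\varphi$ on $\Sigma^d(\cB)$. It has \emph{finite range} if it depends on finitely many coordinates. Its \emph{pressure} is
\[
P(\varphi):=\sup\Big\{h(\mu)-\int\varphi\,d\mu:\mu\in\cM(\Sigma^d(\cB))\Big\},
\]
where $h$ is the Kolmogorov-Sinai entropy. The set of measures attaining the supremum is $\cM_e(\varphi)$. A \emph{face} is a convex set which contains $\mu$ and $\mu'$ whenever it contains $t\mu+(1-t)\mu'$ for some $0<t<1$.
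\end{definition}

Spaces of measures carry the weak$^*$ topology. For laws on a finite set, $\|\cdot\|$ is the total variation distance.

\begin{definition}
A \emph{basic open set} of $[1,+\infty)\times\cM(\Sigma^d(\cB))$ is given by finitely many strict inequalities, each comparing $\beta$ or the measure of a cylinder with a rational number. A set is \emph{effectively closed} if its complement is the union of a list of basic open sets enumerated by a Turing machine. The same term is used for intervals, spaces of configurations and their products. An \emph{effective $F_\sigma$ set} is the union of a uniformly effective sequence of closed sets. A potential is \emph{computable} if a machine produces, on input $n$, a rational-valued finite-range potential at uniform distance at most $2^{-n}$ from it.
\end{definition}

The converse part of Theorem~\ref{thm:main} is Lemma~\ref{lem:converse}. For the direct part we fix $\cB$, $d$ and $\cF$. After enlarging $\cB$ we may assume that its cardinality is a power of two, at least $2$, so that patterns are words of bits. For a pattern $p\in\cB^{\llbracket1,D\rrbracket^d}$, let $\per(p)$ be the invariant measure on the orbit of its periodic extension.

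The model depends on a Turing machine $\MM$, which is chosen last. Let $|\MM|$ be the length of its program. Put $k_0:=C_*2^{|\MM|}$, where $C_*$ is a large integer depending only on $\cB$ and $d$. The scales are
\[
N_k:=(k+k_0)^4,\qquad L_k:=N_0\cdots N_{k-1},\qquad \ell_k:=\lceil\log_2\log_2N_k\rceil,\qquad m_k:=4^{\ell_k},
\]
with $L_0=1$. The choice of $C_*$ ensures, at every level $k\geq0$, all the inequalities below that require $N_k$ to be large. We set
\[
C_k:=\llbracket0,L_k-1\rrbracket\times\llbracket0,L_k^2-1\rrbracket,\qquad \|u\|_k:=\max\big(|u_1|/L_k,\ |u_2|/L_k^2\big),
\]
and write $B_k(u,t)$ for the closed balls of $\|\cdot\|_k$ in $\ZZ^2$. Thus $C_{k+1}$ is an array of $N_k\times N_k^2$ translates of $C_k$.

\begin{definition}\label{def:rules}
A \emph{rule of order $j$} consists of two powers of two $D_j<D_{j+1}$ and of subsets $\cP_{j,i}$, $0\leq i\leq4^j$, of $\cP_j:=\cB^{\llbracket1,D_j\rrbracket^d}$. We read the output of $\MM$ as a finite or infinite list of rules of orders $1,2,\dots$, possibly padded with blanks. Malformed output is ignored.

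A level $k\geq1$ is \emph{active}, and is denoted by $n_j$, if $\ell_k>\ell_{k-1}$, if $\MM$ finishes printing its $j$-th rule at step $\ell_k-\ell_0$, and if $\ell_k$ is at least $2\cdot4^j$ and at least the number of bits of a pattern of size $D_{j+1}$. We define
\[
T_k:\{0,1\}^{\ell_k}\times[0,1]\times\ZZ/2^{\ell_k}\ZZ\to\{0,1\}^{\ell_k}
\]
as follows. If $k$ is inactive, $T_k(w,t,o)=w$. If $k=n_j$, read a pattern $p$ of size $D_{j+1}$ from the first bits of $w$, and a position in $(\ZZ/D_{j+1}\ZZ)^d$ from the last bits of $o$. Let $p'\in\cP_j$ be the pattern at this position in the periodic extension of $p$, and let $i$ be the integer nearest to $4^jt$. Then $T_k(w,t,o)$ is $p'$ if $p'\in\cP_{j,i}$ or if $\cP_{j,i}$ is empty, and is the first element of $\cP_{j,i}$ otherwise. The result is padded with zeros.
\end{definition}

Section~\ref{sec:construction} constructs from $\MM$, effectively, a set of Wang tiles $\tau_0$, a finite abelian group $V_0$, a map $\Phi^t:V_0^3\to V_0$ for each $t\in\tau_0$, and an integer-valued finite-range potential $\psi$ on $\Sigma^2(\cA)$, where $\cA:=\tau_0\times V_0$.

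\begin{definition}
A \emph{run} over $x=(t,\epsilon)\in\Sigma^2(\cA)$ is a configuration $s\in\Sigma^2(V_0)$ that satisfies at every site
\begin{equation}\label{eq:run}
s(i,j)=\Phi^{t(i,j)}\big(s(i-1,j-1),\,s(i,j-1),\,s(i+1,j-1)\big)+\epsilon(i,j).
\end{equation}
Let $\Omega$ be the set of pairs $(x,s)$ where $s$ is a run over $x$, and put $\varphi(x,s):=\psi(x)$.
\end{definition}

Since \eqref{eq:run} determines $\epsilon$ from $(t,s)$, the map $(x,s)\mapsto(t,s)$ conjugates $\Omega$ to the full shift $\Sigma^2(\cA)$. Thus $\varphi$ is an integer-valued finite-range potential on a full shift. It is the potential of Theorem~\ref{thm:main}.

The construction also attaches to each $x$ and each $k$ a family of disjoint translates of $C_k$, the \emph{tiles of level $k$}. A tile $P$ of level $k\geq1$ has a \emph{reading} $\hat\theta(P)\in[0,1]$. Tiles and readings are local functions of $x$. Given any $s\in\Sigma^2(V_0)$, the tile also has a \emph{label} $w(P)\in\{0,1\}^{\ell_k}$, which is a function of $s|_P$. All of this commutes with the shift.

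We write $P_k$ for the tile of level $k$ that contains the origin, when there is one. If the origin lies in column $i$ and row $j$ of the $N_k\times N_k^2$ array $P_{k+1}$, its \emph{offset} is $o_k:=j-i+\mathrm{const}_k\in\ZZ/2^{\ell_k}\ZZ$. The \emph{strip} of a tile is the union of the rows of $\ZZ^2$ that meet it.

The proof rests on three propositions. The first is deterministic.

\begin{proposition}\label{prop:runs}
For $k\geq1$ there is a clopen set $E_k\subseteq\Sigma^2(\cA)$ on which $P_k\subseteq P_{k+1}$ exist and the following hold.
\begin{enumerate}
\item If $s$ satisfies \eqref{eq:run} on the strip of $P_{k+1}$, then $w(P_k)=T_k\big(w,\hat\theta(P_{k+1}),o_k\big)$, where $w$ consists of the first $\ell_k$ bits of $w(P_{k+1})$.
\item Every word of $\{0,1\}^{\ell_k}$ is the label $w(P_k)$ of some $s$ that satisfies \eqref{eq:run} on the strip of $P_k$.
\item If $k$ is inactive then, among the pairs $(x,s)\in\Omega$ with $x\in E_k$, the symbol $s(0)$ is a function of $x|_{B_k(0,200)}$ and $w(P_k)$.
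\end{enumerate}
\end{proposition}

The second says that the tiles survive at positive temperature, and that their readings measure it.

\begin{proposition}\label{prop:base}
For every $\beta\geq1$ the potential $\beta\psi$ has a unique equilibrium measure $\nu_\beta$, and $\beta\mapsto P(\beta\psi)$ is real-analytic. There is a decreasing homeomorphism $\theta:[1,+\infty]\to[0,\theta(1)]\subseteq[0,1]$, computable uniformly in $\MM$, such that for all $k\geq1$ and $\beta\geq1$
\[
\nu_\beta\big(E_k\cap\{|\hat\theta(P_{k+1})-\theta(\beta)|\leq1/\ell_k\}\big)\geq1-4N_k^{-1/2}.
\]
\end{proposition}

These two propositions hold for every $\MM$. The third chooses the machine. Say that an integer $i$ is \emph{$j$-close} to $t$ if $|i4^{-j}-t|\leq4^{-j}$. There are at most three such integers.

\begin{proposition}\label{prop:machine}
There is a machine $\MM$ that prints rules of all orders, for one sequence $(D_j)$ with $D_{j+1}\geq2^jdD_j$, such that all the levels $n_j$ exist and the following constraints hold for every $\beta\geq1$.
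\begin{itemize}
\item[(C1)] If $i$ is $j$-close to $\theta(\beta)$ and $\lambda\in\cF_\beta$, then $\lambda([\cP_{j,i}])>1-2^{-j}$.
\item[(C2)] If $i$ is $j$-close and $i'$ is $(j+1)$-close to $\theta(\beta)$, then $\per(p)([\cP_{j,i}])>1-2^{-j}$ for every $p\in\cP_{j+1,i'}$.
\item[(C3)] The distance from $\per(p)$ to $\cF_\beta$ tends to $0$ as $j\to+\infty$, uniformly over $p\in\cP_{j,i}$ and over the $i$ that are $j$-close to $\theta(\beta)$.
\item[(C4)] For $j\geq2$ let $Q_j:=B_{n_{j-1}+1}(0,201)$. There is a square $\Lambda_j\ni0$ of side at most $L_{n_j}/j$ such that, if $\beta\leq j$,
\[
\int\Big\|\frac1{|\Lambda_j|}\sum_{u\in\Lambda_j}\delta_{\sigma^u(x)|_{Q_j}}-\nu_\beta|_{Q_j}\Big\|\,d\nu_\beta(x)<\frac1j.
\]
\end{itemize}
\end{proposition}

We now prove the main results assuming these propositions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\MM$ from Proposition~\ref{prop:machine}. A run on a square is determined by $x$ on that square and by the values of $s$ along its boundary. Hence an invariant measure on $\Omega$ has the same entropy as its $x$-marginal. Every $x$ has a run, by solving \eqref{eq:run} on upper half-planes and using compactness, so every invariant measure on $\Sigma^2(\cA)$ is such a marginal. Therefore $P(\beta\varphi)=P(\beta\psi)$, which is analytic, and
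\[
\cM_e(\beta\varphi)=\{\text{invariant measures on $\Omega$ whose $x$-marginal is }\nu_\beta\}.
\]

Let $W_j\in\cP_j$ be the pattern written in the first bits of $w(P_{n_j})$, or a fixed pattern if $P_{n_j}$ does not exist. It is a locally constant function of $(x,s)$. For a measure $\mu$, let $\pi_j(\mu)$ be the law of $W_j$ and let $\Theta_j(\mu):=\int\per(W_j)\,d\mu$. For $\lambda\in\cM(\Sigma^d(\cB))$, let $\lambda|_j$ be its marginal on $\cP_j$.

Let $G_j$ be the intersection over $k\geq n_j$ of the events of Proposition~\ref{prop:base}. Since $\ell_{n_j}\geq2\cdot4^j$, we have $\nu_\beta(G_j)\geq1-2^{-j}$. In this proof $C$ denotes absolute constants.

\medskip
{\it Step 1: the map $\Theta$.} Let $\mu\in\cM_e(\beta\varphi)$. On $G_j$, item 1 of Proposition~\ref{prop:runs} gives three facts.
\begin{itemize}
\item The levels strictly between $n_j$ and $n_{j+1}$ only truncate the label. So the first bits of $w(P_{n_j+1})$ spell $W_{j+1}$.
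\item We have $W_{j+1}\in\cP_{j+1,i'}$ for some $i'$ that is $(j+1)$-close to $\theta(\beta)$. Indeed, the reading at level $n_{j+1}$ selects such an $i'$, and $\cP_{j+1,i'}\neq\varnothing$ by (C1).
\item The pattern $W_j$ is the subpattern $W'$ of $W_{j+1}$ selected by $o_{n_j}$, unless $W'\notin\cP_{j,i}$ for some $i$ that is $j$-close to $\theta(\beta)$.
\end{itemize}
Condition on the existence of $P_{n_j+1}$ and on its label. By invariance of $\mu$, the origin is uniformly distributed in this tile. So the conditional law of $o_{n_j}$ is within $2^{\ell_{n_j}}N_{n_j}^{-2}\leq2^{-j}$ of the uniform law. By the first fact, the law of $W'$ is within $C2^{-j}$ of $\Theta_{j+1}(\mu)|_j$. By the second fact and (C2), the exception in the third fact has probability at most $C2^{-j}$. Hence
\begin{equation}\label{eq:onestage}
\big\|\pi_j(\mu)-\Theta_{j+1}(\mu)|_j\big\|\leq C2^{-j}.
\end{equation}
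The fraction of the positions of a cube of side $D_j$ that wrap around a cube of side $D_{j+1}$ is at most $dD_j/D_{j+1}\leq2^{-j}$. Thus, for every invariant measure $\lambda$,
\begin{equation}\label{eq:wrap}
\big\|\Theta_{j+1}(\mu)|_j-\lambda|_j\big\|\leq\big\|\pi_{j+1}(\mu)-\lambda|_{j+1}\big\|+2^{-j}.
\end{equation}
Taking $\lambda=\Theta_{j+2}(\mu)$ gives $\|\Theta_{j+1}(\mu)|_j-\Theta_{j+2}(\mu)|_j\|\leq C2^{-j}$. So $\Theta(\mu):=\lim_j\Theta_j(\mu)$ exists, uniformly in $\beta$ and $\mu$, and
\begin{equation}\label{eq:theta}
\big\|\pi_j(\mu)-\Theta(\mu)|_j\big\|\leq C2^{-j}.
\end{equation}
The map $\Theta$ is therefore continuous, and affine on each fibre. By (C3), the distance from $\per(W_j)$ to the closed convex set $\cF_\beta$ tends to $0$ in probability. Thus $\Theta(\mu)\in\cF_\beta$.

\medskip
{\it Step 2: injectivity.} Let $f$ be a function on $\Omega$ that depends on a finite window, and let $\mu\in\cM_e(\beta\varphi)$. Consider the event that the window lies in $P_{n_j}$ and that $\sigma^u(x)\in G_{j-1}$ for each of its sites $u$. Its probability tends to $1$. On this event, the tiles of the inactive level $n_{j-1}+1$ that meet the window have a label determined by $W_j$. By item 3 of Proposition~\ref{prop:runs}, for large $j$ we have $f=f_j(x|_{Q_j},W_j)$ on this event, where $f_j$ does not depend on $\mu$ and $|f_j|\leq\|f\|_\infty$.

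Average $f_j(x|_{Q_j},W_j)$ over the shifts by $\Lambda_j$. This does not change its integral. Outside an event of probability at most $2/j+2^{-j}$, we have $\Lambda_j\subseteq P_{n_j}$, and these shifts do not change $W_j$. By (C4),
\[
\int f\,d\mu=\sum_{p\in\cP_j}\pi_j(\mu)(p)\int f_j(x|_{Q_j},p)\,d\nu_\beta(x)+o(1).
\]
By \eqref{eq:theta}, the limit of the right-hand side depends only on $\beta$ and $\Theta(\mu)$. So $\Theta$ is injective on $\cM_e(\beta\varphi)$.

\medskip
{\it Step 3: surjectivity.} Let $\lambda\in\cF_\beta$ and $l\geq1$. Draw $x$ according to $\nu_\beta$. For each tile $P$ of level $n_l$, draw an independent pattern with law $\lambda|_l$. Suppose some solution of \eqref{eq:run} on the strip of $P$ has this pattern, padded with zeros, as its label on $P$. Then let $s|_P$ be the lexicographically first restriction of such a solution. Put $s=0$ at all other sites. The law $\mu^l$ of $(x,s)$ is invariant.

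By item 2 of Proposition~\ref{prop:runs}, the solution exists for $P_{n_l}$ on $G_l$. So $\|\pi_l(\mu^l)-\lambda|_l\|\leq2^{-l}$, and \eqref{eq:run} holds at the origin with probability tending to $1$. Any accumulation point $\mu$ of $(\mu^l)$ therefore belongs to $\cM_e(\beta\varphi)$.

The proof of \eqref{eq:onestage} applies to $\mu^l$ for $j<l$, because it uses only labels of tiles contained in $P_{n_l}$. The one change is that, for $j=l-1$, the second fact holds with probability at least $1-C2^{-l}$, by (C1). Summing \eqref{eq:onestage} and \eqref{eq:wrap} as in Step 1, we get $\|\pi_j(\mu^l)-\lambda|_j\|\leq C2^{-j}$ for $j\leq l$. This bound passes to $\mu$, and \eqref{eq:theta} gives $\Theta(\mu)=\lambda$.

\medskip
The map $(\beta,\mu)\mapsto(\beta,\Theta(\mu))$ is thus a continuous bijection from $\mathcal D(\varphi)$ onto $\cF$. It is a homeomorphism, because $\mathcal D(\varphi)$ is compact over each compact interval of $\beta$.
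\end{proof}

\begin{proof}[Proof of the corollaries]
For Corollary~\ref{cor:simulation}, apply the theorem to the phase diagram of the given potential, or to the constant family of the invariant measures carried by $X$.

For the other two, let $\mathcal K\subseteq[1,+\infty)\times\{0,1\}^{\mathbb N}$ be effectively closed with non-empty fibres. Let $b_y$ be the Bernoulli measure on $\{0,1\}^\ZZ$ of parameter $\sum_{j\geq1}2y_j3^{-j}$. Let $\cF_\beta$ be the set of mixtures $\int b_y\,d\varrho(y)$ with $\varrho(\mathcal K_\beta)=1$. By uniqueness of the ergodic decomposition, $\cF_\beta$ is a face and the mixture determines $\varrho$, continuously. The set $\cF$ is effectively closed, by the facts recalled at the start of Section~\ref{sec:computability}. Theorem~\ref{thm:main} thus gives a potential whose equilibrium measures at $\beta$ correspond to the probability measures on $\mathcal K_\beta$.

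Given an effective $F_\sigma$ set $\bigcup_jH_j$, let $\mathcal K$ be defined by the conditions ``$y_j=1$ implies $\beta\in H_j$''. Then $\mathcal K_\beta$ is a singleton exactly when $\beta\notin\bigcup_jH_j$. Conversely, by Lemma~\ref{lem:converse}, the set of $\beta$ with two equilibrium measures at distance at least $1/j$ is effectively closed, uniformly in $j$. This proves Corollary~\ref{cor:coexistence}.

For Corollary~\ref{cor:chaos}, fix $j\geq1$ and construct a Cantor set in each interval $[n,n+1]$. At stage $i\geq1$, remove an open interval of length $2^{-j}4^{-i}$ from the middle of each of the $2^{i-1}$ remaining intervals. Let $U_j^0$ and $U_j^1$ be the unions of the intervals removed at even and at odd stages. Let $\mathcal K$ be defined by the conditions ``$\beta\in U_j^c$ implies $y_j=c$''. The set $U_j^0\cup U_j^1$ has measure $2^{-j-1}$ in each unit interval. So almost every $\beta_0$ is irrational and lies outside this set for some $j$. Both $U_j^0$ and $U_j^1$ then accumulate at $\beta_0$ from each side. The continuous function $\varrho(y_j=1)$ equals $c$ over $U_j^c$, so no choice of equilibrium measures converges.
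\end{proof}

\section{The detailed construction}\label{sec:construction}

We fix the constants $\kappa:=152^2$ and $r:=100\kappa$. When the level $k$ is clear we write $N,\ell,m$ for $N_k,\ell_k,m_k$. A quantity is \emph{polylogarithmic} if it is bounded by a fixed power of $\log N$.

\subsection{The gates and the layout}

A \emph{value of level $k$} is a tuple $(\mathtt a,\mathtt b,\mathtt w,\mathtt n,\mathtt o)$. Here $\mathtt a$ and $\mathtt b$ are bits, $\mathtt w\in\{0,1\}^\ell$, $\mathtt n$ is a counter modulo $2m$, and $\mathtt o$ is a counter modulo $2^\ell$. We identify the set $V_k$ of values with the group $(\ZZ/2\ZZ)^{4\ell+3}$.

There is a finite set of \emph{types}, which does not depend on $k$. Each type $g$ defines a gate $\Phi_k^g:V_k^3\to V_k$, whose arguments are the values at the lower left, below, and at the lower right. The gate returns the value below, modified as in the table. Primes denote fields of the lower left value.

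\begin{center}
\begin{tabular}{ll}
\texttt{idle}& no change\\
\texttt{clear}, \texttt{keep}& set to $0$ all fields, respectively all fields except $\mathtt a$\\
\texttt{load}& $\mathtt b\leftarrow\mathtt a$\\
\texttt{left}, \texttt{right}& copy $\mathtt b$ from the lower left, respectively lower right, value\\
$\mathtt{op}_f$& $\mathtt a\leftarrow f(\mathtt a,\mathtt b)$, for each of the $16$ Boolean functions $f$\\
\texttt{push}& shift the bit $\mathtt b$ into the word $\mathtt w$\\
$\coin_0$, $\coin_1$& add $0$, respectively $1$, to $\mathtt n$\\
\texttt{tick}& add $1$ to $\mathtt o$\\
\texttt{emit}& return $\big(\mathtt a,0,T_k(\mathtt w',\min(1,\mathtt n'/m),\mathtt o'),0,0\big)$\\
\texttt{spread}& return $(\mathtt a,0,\mathtt w',0,0)$
\end{tabular}
\end{center}

For each type $g$ we describe an $N\times N^2$ array of types, the \emph{layout of $g$}, which simulates $\Phi^g_{k+1}$ by gates of level $k$. Time runs upwards. Column $200r$ is the \emph{control column}. Some of the columns $300r,400r,\dots$ are \emph{registers}. The content of a register is its bit $\mathtt a$.

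An \emph{instruction} replaces the content of a target register by a Boolean function $f$ of it and of a source register. The source lies in the same array, or in the adjacent array on the left or right. The instruction is executed by a band of rows. First comes a full row of \texttt{load}. Then fewer than $2N$ full rows of \texttt{left}, or of \texttt{right}, carry the source bit along a diagonal to the target. The next row has $\mathtt{op}_f$ in the target column, and $100r$ idle rows follow.

The registers are divided among nine \emph{processors}. Each processor has \emph{output registers}, which hold one word of $V_{k+1}$, and work registers. The \emph{program} has two rounds.
\begin{enumerate}
\item Each processor copies the $27$ output words of its own array and of the two adjacent arrays. It takes the bitwise majority in each group of nine, and applies $\Phi^g_{k+1}$ to the three results. When all the processors have finished, each writes its result in its output registers.
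\item Each processor copies the nine output words of its own array and takes their majority. When all have finished, each writes its result in its output registers.
\end{enumerate}
Every function is evaluated in the processor's own work registers, by running through all the lines of its truth table. So the sequence of sources and targets does not depend on $g$, and only the functions $f$ do. The number of instructions is $2^{O(\ell)}$, which is polylogarithmic.

From bottom to top, the layout consists of the following parts. Unspecified cells are idle.
\begin{itemize}
\item First there are $200r$ idle rows.
\item Next comes a \emph{ballast row}. From column $\lfloor N/2\rfloor$ on, it contains for each instruction the $15$ types $\mathtt{op}_f$ that this instruction does not use. It has one further cell, of type $\coin_1$ if $g=\coin_1$ and of type $\coin_0$ otherwise.
\item The next row has \texttt{keep} in the output registers and \texttt{clear} elsewhere.
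\item Then come the bands of the program.
\item There are $\ell$ more bands, with \texttt{push} in the control column in place of $\mathtt{op}_f$. They transfer to the control column the first $\ell$ bits of the field $\mathtt w$ of the first output word.
\item In each of the next $m$ rows, the type in the control column is $\coin_0$ or $\coin_1$, chosen freely. These $m$ bits are the \emph{coins}.
\item All the remaining rows have \texttt{tick} in the control column, \texttt{emit} in the next column, and \texttt{spread} in all the columns further right.
\end{itemize}

The registers lie to the left of column $N^{1/2}$, and the last part starts below row $N^{3/2}-N$. A cell in column $i\geq N^{1/2}$ and row $j\geq N^{3/2}$ is called \emph{quiet}. The type at a given position can be computed in polylogarithmic time, since $T_{k+1}$ requires at most $\ell_{k+1}$ steps of $\MM$. The ballast row gives the following property.

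\begin{lemma}\label{lem:balance}
There are integers $M_k(g')$ such that, for every $g$ and all coins $\xi\in\{0,1\}^m$, the layout of $g$ has $M_k(g')$ cells of each type $g'$, except that $|\xi|+\mathbf 1_{\{g=\coin_1\}}$ cells $\coin_0$ are replaced by $\coin_1$. Here $|\xi|$ is the number of ones.
\end{lemma}

\subsection{The tile sets}

\begin{lemma}\label{lem:tiles}
There are non-empty sets of Wang tiles $\tau_k$, of cardinality $N_k^{O(1)}$ and computable from $\MM$ and $k$, whose tiles carry types, with the following properties.
\begin{enumerate}
\item Matching tiles of $\tau_k$ group in a unique way into a grid of $N\times N^2$ arrays, called \emph{macro-tiles}. A macro-tile represents a tile of $\tau_{k+1}$, and its types follow the layout of the type of that tile. Each side of the macro-tile carries one of $S_k$ possible \emph{sharings} of the corresponding colour. Adjacent macro-tiles match if and only if they carry the same sharing of the same colour on their common side.
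\item Given a tile of $\tau_{k+1}$, sharings of its four colours, and the coins, the number of macro-tiles with these data is positive and depends only on $k$.
\item Take a matching array of tiles of $\tau_{k+1}$ and fix coins for each. Choose the sharings on the edges independently and uniformly, and then the macro-tiles independently and uniformly. The law of the pattern seen within $r+3$ cells of a given cell depends only on the position of this cell in its macro-tile, on the type represented by that macro-tile, and on its coins.
\item The set $\tau_k$ is the block presentation of radius $10r$ of a tile set $\tau_k^\circ$. That is, a tile of $\tau_k$ is a matching square of $(20r+1)^2$ tiles of $\tau_k^\circ$, and neighbours match when they agree on their overlap.
\end{enumerate}
\end{lemma}

\begin{proof}
We follow the fixed-point method with variable zoom of~\cite{DRS}, and change the way in which a macro-tile performs its check. Colours of $\tau_k$ are coded by binary words of a common length $O(\log N_k)$. Suppose we are given the text of a program $\Pi$ which is meant to decide, from $\MM$ and $k$, whether four colours and a type form a tile of $\tau_k$.

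\medskip
{\it The constraints.} Consider the space-time diagram of a fixed universal machine that runs $\Pi$ for $\lfloor N^{1/10}\rfloor$ steps on $\MM$, $k+1$ and a candidate tile. It is described by $O(N^{1/5})$ Boolean variables, which include the bits of the candidate, and by $O(N^{1/5})$ constraints taken from a fixed finite list. The system has one solution if the candidate is accepted, and none otherwise. We add constraints saying that the type of the candidate is a given type $g$. Each constraint can be computed from its index and the text of $\Pi$ in polylogarithmic time.

Write each variable as a sum modulo $2$ of three bits, its \emph{shares}. A sharing of a colour is a choice of shares for all its bits. If the shares are chosen uniformly given the variables, then any two shares are independent uniform bits, whatever the variables are.

\medskip
{\it The ladders.} A constraint is now a Boolean function of boundedly many shares. By Barrington's theorem~\cite{Barrington}, for any Boolean function there are permutations $\alpha_1,\dots,\alpha_n$ of five letters, each a function of one input bit, whose product is the identity exactly when the Boolean function is true. Here $n$ is bounded. By padding with identities we arrange that $n$ and the list of shares read do not depend on $g$.

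As in~\cite{Kilian}, take arbitrary permutations $\rho_1,\dots,\rho_{n-1}$, put $\rho_0=\rho_n=1$, and define
\[
\delta_i:=\rho_{i-1}^{-1}\alpha_i\rho_i,\qquad \pi_0:=1,\qquad \pi_i:=\pi_{i-1}\delta_i=\alpha_1\cdots\alpha_i\rho_i.
\]
We draw this as a horizontal ladder. The lower rail carries the $\rho_i$, the rungs carry the $\delta_i$, and the upper rail carries the $\pi_i$. The $i$-th lower node reads one share and computes $\delta_i$. We require $\pi_n=1$. The ladder has $120^{n-1}$ fillings if the constraint holds, and none otherwise. In a uniform filling, each of the two sequences $(\rho_i)_{0<i<n}$ and $(\pi_i)_{0<i<n}$ is uniform and independent of the shares.

\medskip
{\it The drawing.} The \emph{margin} of an $N\times N^2$ array consists of the cells at distance less than $100r$ from its boundary. The other cells form the \emph{interior}. All wires follow the lines of a grid of mesh $100r$. Each share has a horizontal wire in the interior. The ladders are placed side by side above these wires. Each lower node is joined by a vertical wire to the share that it reads.

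The $O(\log N)$ shares of the colours are also led to the four sides, around the ladders, by wires with boundedly many bends. They reach opposite sides at matching positions. They cross the margin in a straight line, at distance at least $200r$ from the corners.

A tile of $\tau^\circ_k$ records its coordinates modulo $(N,N^2)$, its own type, the type $g$ if it lies in the interior, and the contents of the wires through it. The matching rules make the coordinates increase, make $g$ constant on the interior, and transmit the wires. We keep only the tiles whose type agrees with the layout of $g$ and whose node, if any, computes correctly. The layout has no coins in the margin and does not depend on $g$ there. So a tile of the margin is determined by its coordinates and by the share that crosses it, if any.

Let $\tau_k$ be the block presentation of item 4, the type of a block being that of its central tile. Membership in $\tau_k$ is decided from the text of $\Pi$, without running it, in polylogarithmic time. By Kleene's recursion theorem, in its usual self-printing form, we may take for $\Pi$ this very procedure. It then halts on inputs of level $k+1$ within the allotted $\lfloor N^{1/10}\rfloor$ steps.

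\medskip
{\it The properties.} Blocks near the boundary of a macro-tile see a part of the neighbouring margins, and this part is determined by the four sharings. So macro-tiles over $\tau_k$ and over $\tau_k^\circ$ correspond bijectively. Items 1 and 2 follow. The block centred at a corner of the array meets no wire, so $\tau_k\neq\varnothing$.

For item 3, the pattern is a function of the tiles of $\tau_k^\circ$ in a window of radius $12r$. A window that meets two macro-tiles lies in the margins, and sees at most one share. Any other window meets at most one horizontal and one vertical grid line. Besides $g$ and the coins, it sees one of the following: at most two shares; a function of one share and of $\rho_{i-1},\rho_i$; or a function of $\pi_{i-1},\pi_i$. In each case the law does not depend on the values of the variables.
\end{proof}

Refining a tile of high level shows that each $\tau_k$ tiles arbitrarily large rectangles.

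\subsection{The decoding and the potential}

\begin{definition}
A \emph{configuration of level $k$} assigns to each site $u$ a tile of $\tau_k$ or a vacancy, in such a way that the \emph{bodies} $u+C_k$ of the tiles are disjoint. We call $u$ the \emph{corner} of the tile. We view $x=(t,\epsilon)\in\Sigma^2(\cA)$ as a configuration of level $0$: the site $u$ holds the tile $t(u)$ if $\epsilon(u)=0$, and the other symbols of $\cA$ are different kinds of vacancy.

A configuration is \emph{perfect} on a rectangle if the corners in the rectangle are exactly its points in one coset of $L_k\ZZ\times L_k^2\ZZ$, and adjacent tiles among them match. A site $u$ is a \emph{defect} if the configuration is not perfect on $B_k(u,1)$.
\end{definition}

Let $\omega$ have level $k$. Call $u$ \emph{repairable} if the defects of $\omega$ in $B_{k+1}(u,50)$ lie in one ball $B_k(v,r)$, the \emph{hole}. The complement of the hole in $B_{k+1}(u,50)$ is connected, so its tiles lie on a single coset.

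Fix a cell of this coset within $10r+1$ cells of $B_{k+1}(u,49)$. The positions whose blocks see this cell form a square of side $20r+1$. Removing the hole leaves this square non-empty and connected. So all the remaining blocks assign the same tile of $\tau_k^\circ$ to the cell. Two adjacent cells are seen by a common remaining block, so their tiles match. We obtain a perfect configuration on $B_{k+1}(u,49)$ that agrees with $\omega$ outside the hole, which we call the \emph{repair}. Two holes cannot cover the square, so the repair does not depend on the choice of the hole, and the repairs of two nearby sites agree where both are defined.

\begin{definition}
The configuration $\Dec(\omega)$ has a tile at $u$ if $u$ is repairable and is the lower left corner of a macro-tile of the repair. This tile is the one represented by the macro-tile. Its \emph{coins} $\xi$ are those of the macro-tile, and its \emph{reading} is $\hat\theta:=|\xi|/m$. We put $\omega_0:=x$ and $\omega_{k+1}:=\Dec(\omega_k)$. The tiles of level $k$ of $x$ are those of $\omega_k$, identified with their bodies.
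\end{definition}

We shall use two remarks. First, the decoding at $u$ depends only on the set of defects in $B_{k+1}(u,50)$ and on the restriction of $\omega$ to $B_{k+1}(u,2)$. Second, two decoded tiles at distance at most $10$ in $\|\cdot\|_{k+1}$ belong to a common repair. They are thus aligned, and they match if they are adjacent. So $\Dec(\omega)$ is a configuration of level $k+1$, and
\begin{equation}\label{eq:covered}
\text{if $B_{k+1}(u,1)$ is covered by tiles of $\Dec(\omega)$, then $u$ is not a defect of $\Dec(\omega)$.}
\end{equation}

\begin{definition}
Put $J:=68\kappa N_0^5$ and
\[
\psi(x):=J\cdot\mathbf 1\{0\text{ is a defect of }x\}+\mathbf 1\{x(0)\text{ is a tile of type }\coin_1\}.
\]
For $t\in\tau_0$ of type $g$, put $\Phi^t:=\Phi_0^g$. Let $E_k$ be the set of $x$ such that $\omega_k$ has no defect in $B_{k+1}(0,60)$, and all the tiles of level $k$ that meet $B_k(0,40)$ are quiet cells of $P_{k+1}$.
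\end{definition}

\subsection{The runs}

Given $s\in\Sigma^2(V_0)$, we define a partial function $s_k$ from $\ZZ^2$ to $V_k$, starting with $s_0:=s$. Divide $u+C_{k+1}$ into $N\times N^2$ cells, each identified with its corner. A register \emph{shows} a bit if $s_k$ is defined at the three cells of the top row centred on this register, and the middle one has this bit as its field $\mathtt a$. We put $s_{k+1}(u):=v$ if the output registers of at least seven processors show the word $v$.

By induction, $s_k(u)$ depends only on the top row of $u+C_k$, and it takes any prescribed value for a suitable choice of this row. The \emph{label} of a tile of level $k$ with corner $u$ is the field $\mathtt w$ of $s_k(u)$. If $s_k(u)$ is undefined, the label is the zero word.

\begin{lemma}\label{lem:gates}
Let $P$ be a tile of $\omega_k$ with corner $u$ and type $g$. Assume that $s$ satisfies \eqref{eq:run} on the strip of $P$. Then $s_k(u)$ is defined. If $s_k$ is defined at the three sites $u+(iL_k,-L_k^2)$, $i=-1,0,1$, then $s_k(u)$ is the image of these three values under $\Phi_k^g$.
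\end{lemma}

\begin{proof}
For $k=0$ this is \eqref{eq:run} with $\epsilon(u)=0$. Assume the lemma at level $k$, let $P$ have level $k+1$, and consider its repair. In the strip of $P$, every cell of the repair outside the hole has a value. This value is given by the gate of the cell, except possibly in the bottom row and next to the hole. In the bottom row, away from the hole, an output register starts with the bit shown below it if there is one, and with some bit otherwise.

Enlarge the hole by one cell in each direction. Its side is then at most $2r+3$ cells, so it meets at most one register. It meets the non-idle rows of at most one instruction. In that instruction it meets at most one of the diagonals joining a source to its target, since these are $N$ cells apart. So the program is executed correctly, except that at one moment, outside any instruction, the contents of at most two registers are changed. A register met by the enlarged hole in the top row is counted as changed.

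If the change occurs before the second round starts, all the processors read the same data in that round, and the nine final words agree. Otherwise the first round is undisturbed and ends with nine equal words. At least seven of these are intact during the second round. So the processors with no changed register, of which there are at least seven, output this word. In both cases $s_{k+1}(u)$ is defined.

Suppose now that the three values below are defined. Each group of nine input words has at least seven correct words at the start, and at least five after the change. Every processor with no changed register therefore computes the correct result in the first round. There are at least seven such processors, so they recover the same result in the second round.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:runs}]
{\it Item 1.} On $E_k$ there is no hole near $P_{k+1}$. After the program, all nine output words equal the value of $P_{k+1}$. The control column then receives the truncated label $w$ and the sum of the coins, and its counter $\mathtt o$ increases by one in each later row. Following the diagonals, the quiet cell in column $i$ and row $j$ has the value
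\begin{equation}\label{eq:quiet}
\big(0,\,0,\,T_k(w,\hat\theta(P_{k+1}),j-i+\mathrm{const}_k),\,0,\,0\big).
\end{equation}
This fixes the constant in the definition of $o_k$ and proves item 1.

{\it Item 2.} The tile $P_k$ is quiet, so its type is \texttt{spread}. Choose the row of $s$ just below its strip so that the three values below $P_k$ equal $(0,0,w,0,0)$. Solve \eqref{eq:run} upwards and apply Lemma~\ref{lem:gates}.

{\it Item 3.} We start with an observation on a region where $\omega_j$ has no defect. There, all nine output words of a macro-tile equal its value. Above the row of \texttt{clear}, the bits $\mathtt a$ of a macro-tile depend on $s$ only through the values of the three macro-tiles below it. Its bits $\mathtt b$ are copies of bits $\mathtt a$ from at most two macro-tiles away, and its other fields are computed from these and from the coins. The rows under the row of \texttt{clear} are functions of the top row of the macro-tile below. Hence, if $\omega_j$ has no defect in $B_{j+1}(u,10)$, the values of the tiles of level $j$ with corner in $B_j(u,40)$ are determined by $\omega_j$ and by the values of level $j+1$ in $B_{j+1}(u,10)$.

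Now let $(x,s)$ and $(x',s')$ belong to $\Omega$, with $x,x'\in E_k$. Assume that $x=x'$ on $B_k(0,200)$ and that the labels $w(P_k)$ agree. For $j\leq k$, the configurations $\omega_j$ of $x$ and $x'$ agree on $B_k(0,80)$. Suppose that $s(0)\neq s'(0)$. By \eqref{eq:run}, a disagreement at a site of $B_k(0,200)$ forces a disagreement at one of the three sites below it. So there is a path of disagreements from $0$ to the outside of $B_k(0,200)$.

We find points $u_k,\dots,u_0$ of this path with the following property: in $B_j(u_j,40)$ the configuration $\omega_j$ has no defect, and its tiles have the same values for $s$ and $s'$. For $j=0$ this is a contradiction. By \eqref{eq:quiet}, and since $k$ is inactive, we may take $u_k=0$.

Let $u_{j+1}$ be given. It lies in a decoded tile, so the defects of $\omega_j$ in $B_{j+1}(u_{j+1},49)$ lie in one hole. If none of them is in $B_{j+1}(u_{j+1},10)$, put $u_j:=u_{j+1}$. Otherwise they all lie in $B_{j+1}(u_{j+1},11)$, and we follow the path to a point $u_j$ with $22<\|u_j-u_{j+1}\|_{j+1}\leq23$. In both cases $B_{j+1}(u_j,10)$ has no defect of $\omega_j$ and is contained in $B_{j+1}(u_{j+1},40)$, so the observation applies. All the points $u_j$ lie in $B_k(0,24)$, and all the balls used lie in $B_k(0,80)$.
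\end{proof}

\section{Analysis at positive temperature}\label{sec:analysis}

We prove Proposition~\ref{prop:base} by following the Boltzmann weight through the successive decodings. We work on a torus $\TT=(\ZZ/L\ZZ)^2$, where $L$ is large compared with the level under consideration. Defects and decoding are local notions, so they make sense on $\TT$.

\begin{definition}
A \emph{contour of level $k$} is a pair $\gamma=(X,\eta)$, where the \emph{support} $X\subseteq\TT$ is non-empty and connected, and $\eta$ is the restriction to $X$ of a configuration of level $k$. The \emph{size} of $\gamma$, or of $X$, is the least number of balls $B_k(\cdot,1)$ that cover $X$.

A set $\Gamma$ of contours \emph{fits} $\omega$ if the supports are disjoint, if $\omega|_X=\eta$ for each $(X,\eta)\in\Gamma$, and if for each defect $u$ of $\omega$ the ball $B_k(u,1)$ lies in one of the supports.

A function $Z$ on configurations of level $k$ has the \emph{expansion} $(c,z,K)$ if
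\[
Z(\omega)=e^{c|\TT|+z(\omega)}\sum_{\Gamma\text{ fits }\omega}\ \prod_{\gamma\in\Gamma}K(\gamma).
\]
Here $c\in\mathbb C$, $z$ is a complex function of the type, $z(\omega)$ is its sum over the tiles of $\omega$, and $K$ is a translation-invariant complex function. We put
\[
\|K\|_a:=\frac1{|\TT|}\sum_\gamma|K(\gamma)|\,e^{a\size(\gamma)}.
\]
\end{definition}

A contour need not contain a defect. Different regions of $\omega$ may be tiled along different cosets.

\begin{lemma}\label{lem:step}
Let $b>1/2$ and $a\geq4bN_k^5$. Let $Z$ have an expansion $(c,z,K)$ of level $k$, put $\alpha:=z(\coin_0)-z(\coin_1)$, and assume
\[
|\Re z|\leq2b,\qquad\Re\alpha\geq1/4,\qquad\|K\|_a\leq e^{-16\kappa a}.
\]
Let $q:\{0,1\}^m\to[e^{-1},1]$, with $q\equiv1$ unless $\alpha$ is real. Then
\[
Z'(\omega'):=\sum_{\omega:\,\Dec(\omega)=\omega'}Z(\omega)\prod_{P\text{ tile of }\omega'}q(\text{coins of }P)
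\]
has an expansion $(c',z',K')$ of level $k+1$ such that, with $a':=3a/2$,
\begin{gather}
c'=c+L_{k+1}^{-3}\Big(A_k+\sum_gM_k(g)z(g)+\log\sum_{\xi}q(\xi)e^{-\alpha|\xi|}\Big),\label{eq:c}\\
z'=-\alpha\mathbf 1_{\coin_1}+\Delta,\qquad|\Delta|\leq e^{-a},\qquad\|K'\|_{a'}\leq e^{-16\kappa a'}.\label{eq:zK}
\end{gather}
The constant $A_k=O(N^3\log N)$ depends only on $k$. For $q\equiv1$, the logarithm means $m\log(1+e^{-\alpha})$.
\end{lemma}

\begin{proof}
Distances in this proof refer to $\|\cdot\|_{k+1}$, and $\size'$ is the size at level $k+1$. Put $\tilde z:=-\alpha\mathbf 1_{\coin_1}$ and $S:=S_k$. Give a macro-tile the weight $e^{z}q$, where $z$ is summed over its cells. By Lemmas~\ref{lem:balance} and~\ref{lem:tiles}, the macro-tiles that represent a given tile of type $g$, with four given sharings, have total weight
\begin{equation}\label{eq:Xi}
S^{-2}\,\Xi\,e^{\tilde z(g)},
\end{equation}
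where $\log\Xi$ is the bracket in \eqref{eq:c}. This defines $A_k$.

\medskip
{\it Step 1: small contours.} Call a contour \emph{small} if its size is at most $32\kappa$, and \emph{large} otherwise. The \emph{base} of a small contour is the lexicographically first point $v$ of its support. A connected set of size $n$ has diameter at most $3n$ in $\|\cdot\|_k$, so this support lies in $B_k(v,r)$. For a configuration $\bar\omega$ that is perfect around $v$, put
\[
H_v(\bar\omega):=\sum_{\gamma\text{ small with base }v}K(\gamma)\sum_\omega e^{z(\omega)-z(\bar\omega)}.
\]
The inner sum is over the modifications $\omega$ of $\bar\omega$ inside $B_k(v,r)$ which agree with $\gamma$, and whose defects near $v$ have their unit balls in the support of $\gamma$. This quantity depends only on $\bar\omega$ in $B_k(v,r+2)$.

Take a perfect array of tiles of level $k+1$ around $v$. Average $H_v$ over its fillings by matching macro-tiles, with the weights above. By item 3 of Lemma~\ref{lem:tiles}, the average depends only on the position $y\in C_{k+1}$ of $v$ in its tile and on the type $g$ of this tile. Call it $\chi(y,g)$.

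The number of modifications, the factor $|e^{z(\omega)-z(\bar\omega)}|$, and the total mass of the normalized complex weights of the coins have a product less than $e^a$. So $|\chi|\leq e^{a-16\kappa a}$. Put
\[
\Delta(g):=-\sum_{y\in C_{k+1}}\log(1-\chi(y,g)).
\]
Since $\log L_{k+1}=o(N)$, we have $|\Delta|\leq e^{-a}$. For any configuration $\omega'$ of level $k+1$, let $\chi_v(\omega'):=\chi(y,g)$ if $v$ has position $y$ in a tile of type $g$, and $\chi_v(\omega'):=0$ if $v$ lies in no tile. Then
\begin{equation}\label{eq:marks}
1=e^{\Delta(\omega')}\prod_{v\in\TT}(1-\chi_v(\omega'))=e^{\Delta(\omega')}\sum_{I\subseteq\TT}\prod_{v\in I}(-\chi_v(\omega')).
\end{equation}
We call the elements of $I$ \emph{marks}.

\medskip
{\it Step 2: clusters.} Multiply $Z'(\omega')$ by \eqref{eq:marks}, expand $Z$, and fix $\Gamma$ and $I$. An \emph{object} is a contour of $\Gamma$ or a mark. The \emph{skeleton} of an object is the marked site for a mark, the base for a small contour, and the support for a large contour. Its \emph{halo} is the set of sites at distance at most $150$ from its skeleton. Group the objects into \emph{clusters}, the connected components for the relation of overlapping halos. The halo of a cluster is the union of the halos of its objects. Let $U$ be the union of all the skeletons.

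We show that the sum over the $\omega$ that are fitted by $\Gamma$ and decode to $\omega'$ factorizes over the clusters. The defects of such an $\omega$ are within distance $1$ of $U$. So the sum is empty unless
\begin{equation}\label{eq:far}
\text{$\omega'$ has no defect at distance more than $55$ from $U$.}
\end{equation}
Assume \eqref{eq:far}. The conditions on $\omega$ are then equivalent to the following two.
\begin{itemize}
\item[(a)] The tiles of $\omega'$ with corner at distance more than $55$ from $U$ are filled with macro-tiles that represent them, and adjacent fillings match.
\item[(b)] At the sites within distance $57$ of $U$, the configuration $\omega$ agrees with the contours, has only the defects that they allow, and decodes to $\omega'$.
\end{itemize}
Call a tile of $\omega'$ \emph{outer} if its corner is at distance more than $60$ from $U$. The sites in no outer tile are within distance $61$ of $U$. They split into one \emph{core} for each cluster. Each core is determined by its cluster and by the restriction of $\omega'$ to the halo.

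Under (a) there is no defect beyond distance $57$, and skeletons of different clusters are at distance more than $300$. So condition (b) is a conjunction of conditions on the separate cores, and so is the part of (a) that involves no outer tile. The coins of a non-outer tile are also read in its core. Every outer tile has four matching neighbours, and they are all subject to (a).

Fix admissible fillings of the cores. It remains to choose a sharing on each edge between two outer tiles, and then the outer macro-tiles. Let $n_{\rm out}$ be the number of outer tiles, and $\partial$ the number of edges between an outer tile and a core. There are $2n_{\rm out}-\partial/2$ edges between outer tiles. By \eqref{eq:Xi}, the total weight of the remaining choices is
\[
\Xi^{n_{\rm out}}S^{-\partial/2}e^{\tilde z(\text{outer tiles})}.
\]
Moreover, $n_{\rm out}L_{k+1}^3$ is $|\TT|$ minus the total area of the cores. So the term $(\Gamma,I)$ of $Z'(\omega')$ equals $e^{c'|\TT|+z'(\omega')}$ times the product over the clusters of
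\begin{equation}\label{eq:cluster}
\prod_\gamma K(\gamma)\prod_v(-\chi_v(\omega'))\cdot\Big[\Xi^{-|R|/L_{k+1}^3}S^{-\partial_R/2}e^{-\tilde z(\omega'|_R)}\Big]\sum_{\omega|_R}e^{z(\omega|_R)}\prod q.
\end{equation}
Here $\gamma$ and $v$ run over the objects of the cluster, $R$ is its core, and $\partial_R$ counts the edges between $R$ and outer tiles. The sum is over the admissible fillings of $R$, and the last product is over the tiles of $\omega'$ in $R$.

Condition \eqref{eq:far} also factorizes. It says first that the unit ball of every defect of $\omega'$ lies in the halo of a cluster. It says next that the defects whose unit ball lies in a given halo are within distance $55$ of the skeleton of that cluster. We set \eqref{eq:cluster} to zero when this second condition fails. Then \eqref{eq:cluster} depends only on the cluster and on the restriction $\eta'$ of $\omega'$ to its halo $Y$. Define $K'(Y,\eta')$ as the sum of \eqref{eq:cluster} over all the clusters with halo $Y$. This gives an expansion $(c',z',K')$ of $Z'$.

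\medskip
{\it Step 3: cancellation.} Consider a cluster that consists of one mark $v$, or of one small contour with base $v$. Its halo is $Y=B_{k+1}(v,150)$. Every site is repairable, so \eqref{eq:cluster} vanishes unless $\eta'$ is perfect. Let $\eta'$ be perfect. By \eqref{eq:Xi} and the same count of edges, the bracket in \eqref{eq:cluster} is the inverse of the total weight of the perfect fillings of $R$. So the mark contributes $-\chi_v(\eta')$. For the small contours with base $v$, group the fillings according to their repair $\bar\omega$. Together they contribute the average of $H_v(\bar\omega)$, which is $\chi_v(\eta')$. These terms cancel. Only the clusters with at least two objects, or with one large contour, remain in $K'$.

\medskip
{\it Step 4: the norm.} A halo $Y$ is covered by $9N^3\size'(Y)$ translates of $C_k$, and each of them contains at most one corner of level $k$. So there are $\exp(O(N^4\size'(Y)))$ pairs $(\eta',\omega|_R)$. For each pair, the factors of \eqref{eq:cluster} other than $K$ and $\chi$ have modulus at most $\exp(O(bN^4\size'(Y)))$. Altogether these contribute at most $e^{a\size'(Y)/4}$ to the sum over $\eta'$ of the modulus of \eqref{eq:cluster}.

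For an object $o$, let $Y_o$ be its halo and $n_o:=\size'(Y_o)$. Let $|o|$ be $|K(\gamma)|$ for a contour, and $e^{a-16\kappa a}$ for a mark. Size is subadditive, so
\[
\|K'\|_{a'}\leq\frac1{|\TT|}\sum_{\text{remaining clusters}}\ \prod_o|o|\,e^{7an_o/4}.
\]
We bound the sum over clusters of $j\geq2$ objects by a sum over spanning trees, divided by $j!$. At most $|Y_o||Y_{o'}|$ translates of $Y_{o'}$ meet $Y_o$. By Cayley's formula and the bound $|Y_o|\leq9L_{k+1}^3n_o$,
\[
\frac1{j!}\sum_{\text{trees}}\prod_o|Y_o|^{\deg(o)}=\frac1{j!}\Big(\prod_o|Y_o|\Big)\Big(\sum_o|Y_o|\Big)^{j-2}\leq\prod_o(9L_{k+1}^3)^2n_oe^{n_o}\leq\prod_oe^{an_o/4}.
\]
So the clusters of $j$ objects contribute at most $\upsilon^j$, where $\upsilon:=|\TT|^{-1}\sum_o|o|e^{2an_o}$.

A ball of radius $151$ is covered by $\kappa$ unit balls, so a mark has $n_o\leq\kappa$. For a contour of size $n$, walk around a spanning tree of its $n$ covering balls. This takes at most $2n$ steps of length at most $3/N$. Hence the support is covered by $1+10n/N$ unit balls of level $k+1$, and
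\[
2an_o\leq2a\kappa(1+10n/N)\leq2a\kappa+an/2.
\]
Therefore $\upsilon\leq e^{2a\kappa}(\|K\|_a+e^{a-16\kappa a})\leq e^{-13\kappa a}$. A large contour has $n>32\kappa$, so the clusters made of one large contour contribute at most $e^{2a\kappa-16\kappa a}\|K\|_a\leq e^{-30\kappa a}$. In total,
\[
\|K'\|_{a'}\leq e^{-30\kappa a}+2e^{-26\kappa a}\leq e^{-24\kappa a}=e^{-16\kappa a'}.\qedhere
\]
\end{proof}

In this construction $\Delta$ involves only small contours, and $K'(Y,\eta')$ involves only $\chi$ and contours inside $Y$. So, when we iterate the lemma from a finite-range potential, $c$ and $z$ at a given level do not depend on $L$ for large $L$. They are given by explicit finite formulas, which are analytic in the initial data.

\begin{proof}[Proof of Proposition~\ref{prop:base}]
\quad

{\it Step 1: iteration.} Let $\beta$ be complex with $b:=\Re\beta>1/2$, and put $a_k:=4bN_0^5(3/2)^k$. Then $a_k\geq4bN_k^5$ and $bJ=17\kappa a_0$. Let $f$ be a real finite-range function and $t\in\mathbb C$. Consider
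\[
Z_0(x):=\exp\Big(-\sum_{u\in\TT}(\beta\psi-tf)(\sigma^ux)\Big).
\]
Write each factor $e^{tf\circ\sigma^u}$ as $1+(e^{tf\circ\sigma^u}-1)$ and expand. Attach to each chosen factor a ball on which it depends, and to each defect $u$ the ball $B_0(u,1)$. Grouping overlapping balls gives an expansion $(0,z_0,K_0)$ with $z_0=-\beta\mathbf 1_{\coin_1}$.

The ball of a defect, summed over its patterns, has weight at most $|\cA|^9e^{-17\kappa a_0}$. The other balls have weight $O(|t|)$. The tree estimate above then gives $\|K_0\|_{a_0}\leq\frac12e^{-16\kappa a_0}$, provided $|t|$ is small enough in terms of $\beta$ and $f$. We also replace $K_0$ by $\zeta K_0$, with a parameter $|\zeta|<2$. The Boltzmann weight is the case $\zeta=1$.

Apply Lemma~\ref{lem:step} repeatedly with $q\equiv1$. We obtain expansions $(c_k,z_k,K_k)$ and numbers $\alpha_k$ with
\begin{equation}\label{eq:alpha}
\alpha_0=\beta,\qquad|\alpha_{k+1}-\alpha_k|\leq2e^{-a_k}.
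\end{equation}
In particular $|\alpha_k-\beta|\leq1/100$, so the hypotheses of the lemma persist. By \eqref{eq:c} and \eqref{eq:alpha}, $c_k$ and $\alpha_k$ converge locally uniformly to analytic functions $c_\infty$ and $\alpha_\infty$ of $(\beta,t,\zeta)$.

The total mass $\mathcal Z:=\sum_xZ_0(x)$ does not change under decoding. There are $\exp(O(N_k|\TT|/L_k^3))$ configurations of level $k$, and $\sum_\Gamma\prod|K_k(\gamma)|\leq\exp(|\TT|\,\|K_k\|_{a_k})$. Letting first $L$ and then $k$ go to infinity, we get
\begin{equation}\label{eq:upper}
|\TT|^{-1}\log|\mathcal Z|\leq\Re c_\infty+o(1)\qquad(L\to+\infty),
\end{equation}
uniformly in $|\zeta|\leq1$. For real $\beta$ and $t$, this gives $P(\beta\psi-tf)\leq c_\infty(\beta,t,1)$.

\medskip
{\it Step 2: the pressure.} Let $\beta\geq1$ and $t=0$, and write $\mathcal Z(\zeta)$ and $c_\infty(\zeta)$. We claim that $P(\beta\psi)=c_\infty(1)$. The weights $K_k$ may be negative, so the lower bound needs an argument.

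The function $\mathcal Z(\zeta)$ is a polynomial with non-negative coefficients. A configuration on $\TT$ without defects would lift to a periodic configuration of the plane that is perfect at every level. Every $L_k$ would then divide $L$, which is impossible. Hence $\mathcal Z(0)=0$.

Let $L$ run through the factorials. Fix $k$, and tile the square $\llbracket0,L-1\rrbracket^2$ with matching tiles of level $k$. For $\zeta=0$ we have $\Delta=0$ at every step. So, by \eqref{eq:Xi}, the refinements of this tiling down to level $0$ have total weight $\sum e^{z_0}$ at least $\exp\big(L^2(c_k(0)-\beta L_k^{-3})\big)$. Replace their first row and first column by a fixed vacancy, and view them on $\TT$. This costs a factor $e^{O(L)}$, and leaves exactly one contour. Therefore
\[
\liminf_L|\TT|^{-1}\log\frac{d\mathcal Z}{d\zeta}(0)\geq c_\infty(0).
\]
The function $\log|\mathcal Z(\zeta)/\zeta|$ is subharmonic, and $|\mathcal Z(\zeta)|\leq\mathcal Z(1)$ on the unit circle. Write $\langle\cdot\rangle$ for the mean over this circle. With \eqref{eq:upper} we obtain
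\[
\langle\Re c_\infty\rangle=c_\infty(0)\leq\big\langle\min\big(\Re c_\infty,\,P(\beta\psi)\big)\big\rangle.
\]
By continuity, $\Re c_\infty\leq P(\beta\psi)$ on the whole circle. At $\zeta=1$ this proves the claim. In particular the pressure is real-analytic.

\medskip
{\it Step 3: uniqueness.} Let $\nu\in\cM_e(\beta\psi)$. For small real $t$,
\[
c_\infty(\beta,0,1)+t\int f\,d\nu\leq P(\beta\psi-tf)\leq c_\infty(\beta,t,1).
\]
So $\int f\,d\nu=\partial_tc_\infty(\beta,0,1)$ for every finite-range $f$. The equilibrium measure $\nu_\beta$ is therefore unique, and hence ergodic.

\medskip
{\it Step 4: the function $\theta$.} From now on $t=0$ and $\zeta=1$. We have $|\alpha_\infty(\beta)-\beta|\leq1/100$ for $\Re\beta>1/2$. By Cauchy's inequality, $\alpha_\infty'>0$ on $[1,+\infty)$. Put
\[
\theta(\beta):=\frac1{1+e^{\alpha_\infty(\beta)}},\qquad\theta(+\infty):=0.
\]
This is a decreasing homeomorphism onto its image. It is computable uniformly in $\MM$, because each $\alpha_k$ is given by a finite formula and \eqref{eq:alpha} bounds the error.

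\medskip
{\it Step 5: the tiles and their readings.} Fix $\beta\geq1$, $k\geq0$ and a set $\mathcal G\subseteq\{0,1\}^{m_k}$. Let $f(x)=-1$ if the origin is the corner of a tile of level $k+1$ with coins in $\mathcal G$, and $f(x)=0$ otherwise. The partition function of $\beta\psi-f$ is obtained by using $q=\exp(-\mathbf 1_{\mathcal G})$ in the step from $k$ to $k+1$, and $q\equiv1$ in all the other steps. Let $c_\infty^q$ be the resulting limit. The bound \eqref{eq:upper} still holds, so by Step 2
\[
\int f\,d\nu_\beta\leq P(\beta\psi-f)-P(\beta\psi)\leq c^q_\infty-c_\infty.
\]
Let $p$ be the probability of the complement of $\mathcal G$ for independent coins of mean $1/(1+e^{\alpha_k})$. By \eqref{eq:c},
\[
L_{k+1}^3(c^q_{k+1}-c_{k+1})=\log\big(e^{-1}(1-p)+p\big)\leq-1+2p.
\]
For $j>k$ we have $|z_j^q-z_j|=O(e^{-a_k})$, by \eqref{eq:zK} and \eqref{eq:alpha}. The bracket in \eqref{eq:c} is $3N_j^3$-Lipschitz in real $z$. So the later increments of $c^q$ and $c$ differ in total by $O(e^{-a_k}L_{k+1}^{-3})$. Tiles are disjoint and have area $L_{k+1}^3$, so we conclude that
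\begin{equation}\label{eq:cover}
\nu_\beta(P_{k+1}\text{ exists and has its coins in }\mathcal G)=-L_{k+1}^3\int f\,d\nu_\beta\geq1-2p-O(e^{-a_k}).
\end{equation}

Now let $k\geq1$. By \eqref{eq:cover} at level $k-1$ with $p=0$, a given site lies in no tile of level $k$ with probability $O(e^{-a_{k-1}})$. By \eqref{eq:covered} and a union bound, $\omega_k$ has a defect in $B_{k+1}(0,60)$ with probability at most $1/N_k$. The origin is uniformly distributed in $P_{k+1}$, so the condition on quiet cells in $E_k$ fails with probability at most $2N_k^{-1/2}+O(1/N_k)$.

Finally take $\mathcal G=\{\xi:||\xi|/m_k-\theta(\beta)|\leq1/\ell_k\}$. The mean of the coins is within $1/(2\ell_k)$ of $\theta(\beta)$. Hoeffding's inequality gives $p\leq2\exp(-m_k/(2\ell_k^2))\leq1/N_k$. The three failure probabilities add up to at most $4N_k^{-1/2}$.
\end{proof}

\section{Results on computability}\label{sec:computability}

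We use standard facts of computable analysis; see~\cite{Weihrauch}, and~\cite{GST} for spaces of measures. Effectively closed sets are the zero sets of computable non-negative functions. Compact rational intervals, the Cantor space, its space of probability measures, the simplices $\cM(\Sigma^d(\cB))$ and their finite products are effectively compact. On such a space the minimum of a computable function is computable. If a computable function is positive on an effectively closed subset of such a space, this can be certified in finite time. Projection along such a space preserves effectively closed sets. All these statements are uniform.

The next lemma is the converse part of Theorem~\ref{thm:main}. Its computability statement is proved in~\cite{GST} at each given temperature.

\begin{lemma}\label{lem:converse}
For a computable potential $\varphi$ on a full shift, $\mathcal D(\varphi)$ is effectively closed, uniformly in $\varphi$, and its fibres are non-empty faces.
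\end{lemma}

\begin{proof}
Entropy is affine and upper semicontinuous, so the fibres are non-empty faces. The pressure of a finite-range potential is approximated by the partition function of a cube of side $n$, with an explicit error $O(1/n)$. Pressure is $1$-Lipschitz for the uniform norm. So $\beta\mapsto P(\beta\varphi)$ is computable. Let $H_n(\mu)$ be the entropy of the marginal of $\mu$ on $\llbracket1,n\rrbracket^d$, so that $h=\inf_nn^{-d}H_n$. Then $(\beta,\mu)\notin\mathcal D(\varphi)$ if and only if
\[
n^{-d}H_n(\mu)-\beta\int\varphi\,d\mu<P(\beta\varphi)\quad\text{for some }n.
\]
This is an effectively open condition.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:machine}]
We describe a procedure that takes a machine $\MM$ as a parameter and prints rules. By Kleene's recursion theorem, some $\MM$ has the same output as the procedure with parameter $\MM$. Proposition~\ref{prop:base} holds for every machine, so the procedure may use $\theta$, $\psi$ and the properties of $\nu_\beta$ without circularity.

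\medskip
{\it The rules.} Write $\cM:=\cM(\Sigma^d(\cB))$. The set
\[
\cF^\theta:=\{(\theta(\beta),\lambda):(\beta,\lambda)\in\cF\}\cup(\{0\}\times\cM)\subseteq[0,1]\times\cM
\]
is effectively closed, uniformly in $\MM$. Its fibres are faces, possibly empty. Let it be the zero set of a computable function $F\geq0$. Let $I_{j,i}:=[(i-2)4^{-j},(i+2)4^{-j}]\cap[0,1]$.

Suppose the sets of order $j-1$ have been chosen. Let $O_{j,i}$ be the open set of the $\lambda\in\cM$ such that
\[
\min_{t\in I_{j,i}}F(t,\lambda)<1/j
\]
and such that, if $j\geq2$,
\[
\lambda([\cP_{j-1,i'}])>1-2^{-(j-1)}\quad\text{whenever }I_{j,i}\subseteq I_{j-1,i'}.
\]
We search for a power of two $D_j\geq2^{j-1}dD_{j-1}$, where $D_0:=1$, and for sets $\cP_{j,i}$ such that for all $i$:
\begin{itemize}
\item[(a)] $\lambda([\cP_{j,i}])>1-2^{-j}$ for every $(t,\lambda)\in\cF^\theta$ with $t\in I_{j,i}$;
\item[(b)] $\per(p)\in O_{j,i}$ for every $p\in\cP_{j,i}$.
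\end{itemize}
Both conditions can be certified in finite time when they hold. So the search ends, provided that a solution exists.

For a size $D$, let $\cP_{j,i}$ consist of all the patterns $p$ with $\per(p)\in O_{j,i}$. We claim that (a) holds for all large $D$. Otherwise there are sizes $D\to+\infty$ and pairs $(t_D,\lambda_D)\to(t,\lambda)$ in $\cF^\theta$, with $t_D\in I_{j,i}$, for which it fails. Let $\varrho_D$ be the law of $\per(p)$ when the pattern $p$ of size $D$ is drawn from $\lambda_D$. Then $\varrho_D(O_{j,i})\leq1-2^{-j}$. An accumulation point $\varrho$ of $(\varrho_D)$ satisfies the same bound, because $O_{j,i}$ is open. As in \eqref{eq:wrap}, the barycentre of $\varrho$ is $\lambda$. A measure whose barycentre lies in a closed face is carried by that face, so $\varrho$ is carried by the fibre $\cF^\theta_t$. This fibre is contained in $O_{j,i}$, by (a) at order $j-1$. This contradiction proves the claim.

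Constraint (C1) follows from (a). If $i$ is $j$-close and $i'$ is $(j+1)$-close to the same number, then $I_{j+1,i'}\subseteq I_{j,i}$, so (C2) follows from (b). By (b) again, any accumulation point $\lambda$ of measures $\per(p)$ as in (C3) satisfies $F(\theta(\beta),\lambda)=0$. It thus lies in $\cF_\beta$, which proves (C3).

\medskip
{\it The timing.} Before it prints the rule of order $j\geq2$, the procedure simulates $\MM$ until $\MM$ has printed its rule of order $j-1$. For the fixed point this does happen, by induction. The procedure then knows $n_{j-1}$ and $Q_j$. It searches for a square $\Lambda_j=\llbracket0,2^n-1\rrbracket^2$ that satisfies the inequality of (C4) for all $\beta\in[1,j]$.

Such a square exists. The integral in (C4) tends to $0$ as $n\to+\infty$, by the ergodic theorem. It is non-increasing in $n$, by convexity and invariance. It is continuous in $\beta$, since $\beta\mapsto\nu_\beta$ has a closed graph. By Dini's theorem the convergence is uniform on $[1,j]$. The inequality can also be certified, because the integral is a computable function of the measure and $\mathcal D(\psi)$ is effectively closed by Lemma~\ref{lem:converse}.

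Finally the procedure prints the rule, padded with blanks. The sequence $\ell_k$ increases by steps of one. So there is exactly one level $k$ such that $\ell_k>\ell_{k-1}$ and the printing ends at step $\ell_k-\ell_0$. Printing takes at least one step for each symbol, so a long enough padding makes $\ell_k$ and $L_k$ as large as we wish. We choose the padding so that $k$ is active in the sense of Definition~\ref{def:rules} and, for $j\geq2$, so that $L_k/j$ exceeds the side of $\Lambda_j$. Then $n_j=k$ exists and (C4) holds.
\end{proof}

\end{document}
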